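\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Termination of almost all log flips]
{On termination of almost all sequences of log flips}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
\newtheorem{say}[thm]{}

\begin{document}

\begin{abstract}
We prove a measure-theoretic form of the termination conjecture for dlt pairs in every dimension. After discarding a set of flips of arbitrarily small total weight, every sequence of flips is finite. As a consequence, the minimal model program with scaling terminates with probability one even if the scaling divisor is drawn anew at every step.
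\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The minimal model program (MMP, for short) allows a free choice of a negative extremal ray at each step. The termination conjecture, or log Flip Conjecture II, predicts that no choices lead to an infinite sequence of flips
$$
(X_0,B_0)\dashrightarrow (X_1,B_1)\dashrightarrow (X_2,B_2)\dashrightarrow\cdots .
$$
In dimension $4$, terminal flips were treated in \cite{kmm}, canonical flips in \cite{f1}, semi-stable log flips in \cite{f2}, and many klt flips in \cite{ahk}. The $4$-dimensional case with rational boundary was settled recently (see \cite{oai}). For dimension $5$, see \cite{tran} and the work of Liu mentioned there. Ji \cite{ji} treats sequences which start from a Gorenstein terminal $6$-fold.

In arbitrary dimension, termination is known after restricting either the pair or the choice of rays. Hashizume \cite{hashizume} proved it for klt pairs with big boundary. For the MMP with scaling, where one ample divisor chosen at the start directs all the steps, see \cite{bchm} and \cite{hw}. By \cite{s2} and \cite{landi}, the full conjecture would follow from the ACC for minimal log discrepancies.

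We do not prove the full conjecture. We show that, in every dimension and with no positivity assumption, infinite sequences are negligible in the following sense.

Let $(X,B)$ be a $\mathbb Q$-factorial projective dlt pair over $\mathbb C$, where $B$ is a $\mathbb Q$-divisor, and let $X\to Y$ be a morphism to a projective variety. We call a Borel probability measure $\mu$ on $N^1(X/Y)$ {\em admissible} if it vanishes on hyperplanes and is positive on non-empty open sets. Non-degenerate Gaussian measures are admissible. Let $\mathcal F$ be the set of all the flips which occur in some sequence of extremal $(K_X+B)$-flips over $Y$. For a flip
$$
\begin{matrix}
e\colon\ X_e & \dashrightarrow & X_e^+\\
\quad\ \ {\scriptstyle\phi}\searrow & & \swarrow{\scriptstyle\phi^+}\\
 & W &
\end{matrix}
$$
in $\mathcal F$, we identify $N^1(X_e/Y)$ with $N^1(X/Y)$ and put
$$
U(e):=\phi^*\Amp(W/Y)+\mathbb R(K_X+B),\qquad w(e):=\mu(U(e)).
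$$
The open cone $U(e)$ is the shadow of the wall of $e$ in the direction of $K_X+B$. We call $w(e)$ the {\em weight} of $e$.

\begin{thm}[Termination outside a small set of flips]\label{main}
Let $(X,B)\to Y$ be as above and let $\mu$ be admissible. For every $\varepsilon>0$, there is a subset $\mathcal E\subset\mathcal F$ with
$$
\sum_{e\in\mathcal E}w(e)<\varepsilon
$$
and with the following property. A sequence of extremal $(K_X+B)$-flips over $Y$ is finite whenever it contains only finitely many members of $\mathcal E$.
\end{thm}

The sum $\sum_{e\in\mathcal F}w(e)$ is the average number of walls met by a line parallel to $K_X+B$. We do not know whether it is finite, and the proof does not use this.

Now consider the following {\em random MMP}. On the current model, draw a class $G$ from $\mu$, subject to the condition that $G+t(K_X+B)$ is ample over $Y$ for some $t\in\mathbb R$. Perform one step of the MMP with scaling of this ample class. Then forget $G$ and repeat. See Definition \ref{random} for the precise rule. It does not exclude any negative extremal ray on any model.

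\begin{cor}[Termination of the random MMP]\label{cor}
Let $(X,B)\to Y$ be as above and let $\mu$ be admissible. Every finite sequence of steps of the $(K_X+B)$-MMP over $Y$ occurs in the random MMP with positive probability. With probability one, the random MMP ends with a log minimal model or a Mori fiber space over $Y$.
\end{cor}

In particular, we can take $Y$ over a curve $C$ such that $(X,B)\to C$ is a dlt morphism. Thus the main theorem of \cite{f2} on semi-stable log flips holds almost surely in every dimension.

The proof uses two recent results. The first is Shokurov's bound for minimal log discrepancies.

\begin{thm}[{\cite[Corollary 1.4]{landi}}]\label{mld}
Let $T$ be a normal variety, $\Delta$ an effective $\mathbb Q$-divisor such that $K_T+\Delta$ is $\mathbb Q$-Cartier, and $o\in T$ a closed point. Then some prime divisor over $T$ with center $o$ has log discrepancy at most $\dim T$ with respect to $(T,\Delta)$.
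\end{thm}

The second is termination with scaling.

\begin{thm}\label{scaling}
Let $(X,B)\to Y$ be as above. Then the $(K_X+B)$-MMP over $Y$ with scaling of a relatively ample $\mathbb R$-divisor terminates.
\end{thm}

If $K_X+B$ is not pseudo-effective over $Y$, this is contained in \cite{bchm}. Otherwise it follows from the existence of a log minimal model by \cite{bchm} and \cite[Theorem 4.1]{birkar}. Hacon and Wang \cite{hw} proved that minimal models exist for klt pairs. The relative version is obtained by adding the pull-back of a sufficiently ample divisor to the boundary, and the lc case then follows from \cite{lt}.

Our main tool is a {\em relative difficulty}. It counts the valuations whose log discrepancies have passed a fixed number, while Shokurov's difficulty \cite{s1} counts those which have not. We prove in Proposition \ref{key} that, along any infinite sequence of flips, one member of a fixed countable family of relative difficulties stays finite and tends to infinity.

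Several ingredients come from earlier work. The cone in Lemma \ref{cross} is the description of flips by $\mathbb G_m$-quotients due to Reid and Thaddeus (see \cite{thaddeus}). Lemma \ref{finite} deals with the analogues of the echoes of \cite{ahk}. Lemma \ref{reduce} is a part of the proof of special termination (see \cite{f3}). The formulation of Theorem \ref{main} imitates Fuglede's families of curves of modulus zero \cite{fuglede}.

\begin{notation}
We follow the terminology of \cite{km}. The space $N^1(X/Y)$ has real coefficients, and $\Amp(X/Y)$ is its open cone of relatively ample classes. The pair $(X,B)$, the morphism $X\to Y$ and the admissible measure $\mu$ are fixed from now on. We write $\mathcal N:=N^1(X/Y)$, and $D\in\mathcal N$ is the class of $K_X+B$.
\end{notation}

\section{Preliminaries}\label{sec2}

This section fixes the definitions and records the standard facts that we use.

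\begin{say}
We begin with log discrepancies. It is important to allow multiples of divisors.
\end{say}

\begin{defn}
A {\em valuation} over a normal variety $V$ means a valuation $v=m\ord_E$ of $\mathbb C(V)$, where $E$ is a prime divisor over $V$ and $m$ is a positive integer. If $K_V+\Delta$ is $\mathbb Q$-Cartier, we put
$$
A_{V,\Delta}(v):=m\,(1+a(E,V,\Delta)).
$$
For a $\mathbb Q$-Cartier divisor $L$ on $V$, the number $v(L)$ is $m$ times the coefficient of $E$ in the pull-back of $L$.
\end{defn}

\begin{say}\label{models}
A {\em model} is a pair $(X',B')$, together with a birational map from $X$, which is obtained from $(X,B)$ by finitely many extremal flips over $Y$. We include $(X,B)$ itself, and we identify two models if the induced map between them is an isomorphism. These flips exist by \cite{bchm}, and every model is $\mathbb Q$-factorial, projective and dlt. We write $X'\preceq X''$ if $X''$ is obtained from $X'$ by finitely many flips, possibly none.

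By the cone theorem, the set of models and the set $\mathcal F$ are countable. Taking strict transforms identifies $N^1(X'/Y)$ with $\mathcal N$. If the ample cones of two models meet, then they share a rational class, and so the two models coincide.

Let $e\in\mathcal F$, with base $W$. The flipping and flipped loci are the inverse images of the same closed set $\Xi\subset W$. On a common resolution, we have
\begin{equation}\label{eq:neg}
p^*(K_{X_e}+B_e)=q^*(K_{X_e^+}+B_e^+)+F,
\end{equation}
where $F$ is effective and its support is the whole inverse image of $\Xi$ (see \cite[Lemmas 3.38 and 3.39]{km}). In particular, a sequence of flips never returns to an earlier model.
\end{say}

\begin{say}\label{strata}
A {\em stratum} of a model $(X',B')$ is either $X'$ or an lc center of $(X',B')$. There are finitely many strata. Each stratum $V$ is normal, and adjunction gives a dlt pair $(V,\Delta_V)$ with
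$$
K_V+\Delta_V\sim_{\mathbb Q}(K_{X'}+B')|_V .
$$
The non-klt locus $\lfloor\Delta_V\rfloor$ is the union of the strata properly contained in $V$ (see \cite[Theorems 4.16 and 4.19]{kollar}). If $r_0B$ is integral, then one minus any coefficient of $\Delta_V$ belongs to
$$
\Lambda:=\left\{\frac{l}{mr_0}\ \middle|\ l,m\in\mathbb Z,\ 0\leq l\leq r_0,\ m\geq 1\right\}
$$
(see \cite{f3}). The set $\Lambda\cap[\delta,1]$ is finite for every $\delta>0$. We abbreviate $A_{V,\Delta_V}$ to $A_V$.

By \eqref{eq:neg}, the strata of $X_e^+$ are exactly the strict transforms $V^+$ of the strata $V$ of $X_e$ which are not contained in the flipping locus. For such a $V$, choose the resolution to be an isomorphism over the generic point of $V$, and restrict \eqref{eq:neg} to the strict transform of $V$. This gives the next lemma.
\end{say}

\begin{lem}\label{mono}
We have $A_V(v)\leq A_{V^+}(v)$ for every valuation $v$ over $V$. The inequality is strict if and only if the center of $v$ maps into $\Xi$.
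\end{lem}

\begin{say}\label{shadow}
Next, we discuss shadows. For a model $X'$ and $G\in\mathcal N$, consider the open interval
$$
I(G,X'):=\{t\in\mathbb R\mid G+tD\in\Amp(X'/Y)\},
$$
and put $U(X'):=\{G\in\mathcal N\mid I(G,X')\neq\emptyset\}$. For fixed $G$, the intervals attached to distinct models are disjoint. If $R$ is a $D$-negative extremal ray of $\NE(X'/Y)$ with contraction $\phi\colon X'\to W$, we put
$$
U(X',R):=\phi^*\Amp(W/Y)+\mathbb RD .
$$
When $R$ is the ray of a flip $e$, this is the cone $U(e)$ of Section \ref{sec1}.

We call $G$ {\em general} if $G\cdot z\neq G\cdot z'$ whenever $z$ and $z'$ span distinct extremal rays of one model and $D\cdot z=D\cdot z'=-1$. This excludes countably many hyperplanes. So $\mu$-almost every $G$ is general.
\end{say}

\begin{lem}\label{select}
Let $X'$ be a model on which $D$ is not nef over $Y$.
\begin{itemize}
\item[(1)] The sets $U(X',R)$ are non-empty, open, pairwise disjoint, and contained in $U(X')$.
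\item[(2)] Every general $G\in U(X')$ lies in one of them.
\item[(3)] If $e\in\mathcal F$ and $G\in U(e)$, then $G\in U(X_e^+)$ and
$$
t(G,e):=\sup I(G,X_e)=\inf I(G,X_e^+).
$$
\end{itemize}
\end{lem}

\begin{proof}
The cone $\phi^*\Amp(W/Y)$ is open in the hyperplane $R^\perp$, which does not contain $D$. Hence $U(X',R)$ is open and non-empty.

Suppose that $G+t_0D\in\phi^*\Amp(W/Y)$. Since $-D$ is $\phi$-ample, $G+tD$ is ample over $Y$ for $t$ slightly less than $t_0$. Thus $G\in U(X')$ and $t_0=\sup I(G,X')$. Moreover, $R$ is the face of $\NE(X'/Y)$ on which $G+t_0D$ vanishes, so $G$ determines $R$. This proves (1). The same argument on $X_e^+$, where $D$ is $\phi^+$-ample, proves (3).

For (2), note that $t_0:=\sup I(G,X')$ is finite because $D$ is not nef. The class $L:=G+t_0D$ is nef and not ample over $Y$, and $D$ is negative on the non-zero elements of the face $L^\perp\cap\NE(X'/Y)$. By the cone theorem and the generality of $G$, this face is a single ray $R$. By the contraction theorem, $L=\phi^*L_W$. Let $H$ be ample on $W$. The cone $\NE(X'/Y)$ is polyhedral near $R$, so $L-\delta\phi^*H$ is nef over $Y$ for small $\delta>0$. Therefore $L_W$ is ample over $Y$.
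\end{proof}

If $G\in U(X',R)$, we say that $G$ {\em selects} $R$ on $X'$.

\begin{lem}\label{line}
Let $G$ be general and put $\mathcal F_G:=\{e\in\mathcal F\mid G\in U(e)\}$.
\begin{itemize}
\item[(1)] The function $e\mapsto t(G,e)$ is injective on $\mathcal F_G$.
\item[(2)] If $e,e'\in\mathcal F_G$ and $t(G,e)<t(G,e')$, then $X_e^+\preceq X_{e'}$.
\item[(3)] For each $e\in\mathcal F_G$, only finitely many $e'\in\mathcal F_G$ satisfy $t(G,e)<t(G,e')$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $e\in\mathcal F_G$ and $t_*\in I(G,X_e)$. Starting from $X_e$, flip the ray selected by $G$ for as long as there is such a ray and it is of flipping type. This is an initial part of the MMP with scaling of the ample class $G+t_*D$. By Theorem \ref{scaling}, we obtain a finite sequence
\begin{equation}\label{eq:chain}
X_e=X'_0\dashrightarrow X'_1\dashrightarrow\cdots\dashrightarrow X'_k .
\end{equation}
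By Lemma \ref{select} (3), the intervals $I(G,X'_j)$ are consecutive. Put $t^*:=\sup I(G,X'_k)$. Then these intervals cover $(t_*,t^*)$ up to a finite set.

If $t^*<\infty$, then $G$ selects a ray $R$ on $X'_k$ whose curves cover a subset of codimension at most one. A divisor which moves without fixed components is non-negative on $R$. Hence so is every class which is ample over $Y$ on some model. Since $(G+tD)\cdot R<0$ for $t>t^*$, no interval $I(G,X'')$ contains such a $t$.

In all cases, a model $X''$ such that $I(G,X'')$ meets $(t_*,\infty)$ must be one of the $X'_j$. So every $e'\in\mathcal F_G$ with $t(G,e')\geq t(G,e)$ is one of the flips in \eqref{eq:chain}. The three assertions follow.
\end{proof}

\begin{defn}[Random MMP]\label{random}
Start from $(X,B)$. If $D$ is nef over $Y$ on the current model $X'$, we stop. Otherwise we choose the $D$-negative extremal ray $R$ with probability
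$$
\frac{\mu(U(X',R))}{\mu(U(X'))},
$$
regardless of the earlier choices. By Lemma \ref{select}, these numbers are positive and their sum is one. If $R$ is of flipping type, we flip it and continue. If $R$ is of fiber type, we stop. If $R$ is divisorial, we contract it and start again with the new pair and the push-forward of $\mu$. The new measure is admissible because the push-forward of divisor classes is a surjective linear map.
\end{defn}

\section{Preparation}\label{sec3}

In this section, we construct the relative difficulties. First, we show that every flip moves some log discrepancy across a member of a fixed finite set.

\begin{lem}\label{cross}
Let $V\to Z\leftarrow V^+$ be small projective birational morphisms of normal varieties of dimension $k$. Let $\Delta$ be an effective $\mathbb Q$-divisor on $V$ with strict transform $\Delta^+$, and let $r$ be a positive integer such that $r\Delta$ is integral. Assume that $-(K_V+\Delta)$ and $K_{V^+}+\Delta^+$ are ample over $Z$, and that the functions $A:=A_{V,\Delta}$ and $A^+:=A_{V^+,\Delta^+}$ are not equal. Then there are a valuation $v$ and a number $c\in\frac1r\mathbb Z$ such that
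$$
A(v)<c<A^+(v)\quad\text{and}\quad c\leq k+1 .
$$
\end{lem}

\begin{proof}
Fix a non-zero rational $k$-form $\omega$ and use it to define all the canonical divisors. Put $L_V:=r(K_V+\Delta)$, and let $L_Z$ and $L_{V^+}$ be its strict transforms. Since $A\neq A^+$, there is a closed point $z\in Z$ at which $L_Z$ is not $\mathbb Q$-Cartier. We replace $Z$ with an affine neighborhood of $z$. For $m\in\mathbb Z$, put
$$
R_m:=H^0(Z,mL_Z)=H^0(V,mL_V)=H^0(V^+,mL_{V^+})\subset\mathbb C(Z).
$$
By the ampleness assumptions, the non-negative and the non-positive parts of
$$
R:=\bigoplus_{m\in\mathbb Z}R_ms^m\subset\mathbb C(Z)[s,s^{-1}]
$$
are finitely generated. So $T:=\Spec R$ is a variety of dimension $k+1$.

The inverse image $T^\circ\subset T$ of the non-singular locus of $Z$ is a $\mathbb G_m$-bundle over that locus, and $H^0(T^\circ,\mathcal O_{T^\circ})=R$. Hence $T$ is normal and $T\setminus T^\circ$ has codimension at least two. Let $\Delta_T$ be the closure of the pull-back of $\Delta$ to $T^\circ$, and define $K_T$ by the form $\Omega:=\omega\wedge ds/s$. On $T^\circ$, the divisors of $\Omega$ and $s$ are the pull-backs of $K_Z$ and $L_Z$. Therefore
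$$
r(K_T+\Delta_T)=\ddiv(s).
$$

For $m\neq0$, we have $R_mR_{-m}\subset\mathfrak m_z$, since otherwise $mL_Z$ would be Cartier at $z$. Thus $\mathfrak m_z\oplus\bigoplus_{m\neq0}R_ms^m$ is the maximal ideal of a closed point $o\in T$. By Theorem \ref{mld}, there is a prime divisor $F$ over $T$ with center $o$ such that
\begin{equation}\label{eq:mld}
1+\ord_F(\Omega)-\frac{\beta}{r}\leq k+1,\quad\text{where }\beta:=\ord_F(s)\in\mathbb Z .
\end{equation}

The restriction $v$ of $\ord_F$ to $\mathbb C(Z)$ is positive on $\mathfrak m_z$. A non-trivial restriction of a divisorial valuation is divisorial, so $v$ is a positive integral multiple of some $\ord_E$. Choose a uniformizer $x_1$ at $E$, and units $x_2,\dots,x_k$ whose residues form a transcendence basis of $\mathbb C(E)$. Write
$$
\omega=h\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_k}{x_k}.
$$
Then $\ord_E(h)=1+\ord_E(\omega)$, which gives
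\begin{equation}\label{eq:A}
A(v)=v(h)-\frac{v(L_V)}{r},\qquad A^+(v)=v(h)-\frac{v(L_{V^+})}{r}.
\end{equation}
A wedge product of logarithmic differentials has at most a simple pole along $F$. So $v(h)\leq1+\ord_F(\Omega)$. By \eqref{eq:mld}, the number
$$
c:=v(h)-\frac{\beta}{r}\in\frac1r\mathbb Z
$$
is at most $k+1$.

Take $m>0$ such that $mL_{V^+}$ and $-mL_V$ are Cartier and generated by global sections. Choose $g\in R_m$ and $g'\in R_{-m}$ which generate the corresponding invertible sheaves at the centers of $v$. Then
$$
v(g)=-m\,v(L_{V^+}),\qquad v(g')=m\,v(L_V).
$$
Both $gs^m$ and $g's^{-m}$ vanish at $o$, so they have positive order along $F$. This means that
$$
v(L_{V^+})<\beta<v(L_V).
$$
By \eqref{eq:A}, we obtain $A(v)<c<A^+(v)$.
\end{proof}

\begin{ex}[Francia flip]
Let $\mathbb G_m$ act on $T=\mathbb A^4$ with weights $(2,1,-1,-1)$, and let $V\dashrightarrow V^+$ be the resulting $3$-fold flip. Take $F$ to be the exceptional divisor of the blow-up of the origin. Then $v$ is the monomial valuation with weights $(0,\frac12,\frac32,\frac32)$ on $V$ and $(3,2,0,0)$ on $V^+$. So $A(v)=\frac72$, $c=4$, and $A^+(v)=5$.
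\end{ex}

Infinitely many valuations may cross $c$ in a single flip. The next lemma says that a lower level is then crossed as well.

\begin{lem}\label{finite}
Let $(V,\Delta)$ and $(V^+,\Delta^+)$ be birational projective lc pairs, with log discrepancy functions $A\leq A^+$. Assume that $(V,\Delta)$ is klt at the generic point of the center of every valuation $v$ with $A(v)<A^+(v)$. For $c\in\mathbb Q$, put
$$
\Sigma(c):=\{v\mid A(v)<c\leq A^+(v)\}.
$$
If $\Sigma(c-j)=\emptyset$ for every positive integer $j$, then $\Sigma(c)$ is finite.
\end{lem}

\begin{proof}
Take a common log resolution $\widetilde V$. Let $E=\sum E_l$ be a simple normal crossing divisor on $\widetilde V$ which contains the exceptional divisors and the strict transforms of both boundaries. For a valuation $v$, put $j(v):=A_{\widetilde V,E}(v)$. This is a non-negative integer, and
\begin{align*}
A(v)&=j(v)+\sum_l v(E_l)A(\ord_{E_l}),\\
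A^+(v)&=j(v)+\sum_l v(E_l)A^+(\ord_{E_l}).
\end{align*}

Let $v\in\Sigma(c)$. Then $J:=\{l\mid v(E_l)>0\}$ is not empty. Consider the component of $\bigcap_{l\in J}E_l$ which contains the center of $v$. Let $v_0$ be the monomial valuation at its generic point with the integral weights $v(E_l)$. Since $j(v_0)=0$, the formulas show that $v_0\in\Sigma(c-j(v))$. By assumption, $j(v)=0$. The lc places of a simple normal crossing pair are monomial, so $v=v_0$.

For $l\in J$, the image of $E_l$ in $V$ contains the center of $v$. Hence $A(\ord_{E_l})>0$ and $v(E_l)<c/A(\ord_{E_l})$. This leaves finitely many possibilities for $v$.
\end{proof}

The following lemma lets us apply Lemmas \ref{cross} and \ref{finite} to dlt pairs. If $(X,B)$ is klt, then it holds with $V_i=X_i$.

\begin{lem}\label{reduce}
Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be an infinite sequence of flips. After omitting finitely many terms, we can find strata $V_i\subset X_i$, which are strict transforms of one another, with the following properties. Here $\Delta_i:=\Delta_{V_i}$, and $Z_i$ is the normalization of the image of $V_i$ in the base of the $i$-th flip.
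\begin{itemize}
\item[(1)] The morphisms $V_i\to Z_i\leftarrow V_{i+1}$ are small and birational, and $\Delta_{i+1}$ is the strict transform of $\Delta_i$.
\item[(2)] The divisors $-(K_{V_i}+\Delta_i)$ and $K_{V_{i+1}}+\Delta_{i+1}$ are ample over $Z_i$.
\item[(3)] If $A_{V_i}(v)<A_{V_{i+1}}(v)$, then the center of $v$ on $V_i$ is disjoint from $\lfloor\Delta_i\rfloor$.
\item[(4)] We have $A_{V_i}\neq A_{V_{i+1}}$ for infinitely many $i$.
\end{itemize}
\end{lem}

\begin{proof}
We renumber the sequence each time that we omit terms. Let $\Xi_i\subset W_i$ be the image of the $i$-th flipping locus. The number of strata does not increase. So we may assume that no flipping locus contains a stratum, and we identify the strata of all the $X_i$.

Say that the $i$-th flip {\em meets} a stratum if the image of that stratum in $W_i$ intersects $\Xi_i$. Every flip meets the stratum $X$. Choose a minimal stratum $V$ among those which are met by infinitely many flips. We may assume that no flip meets a stratum properly contained in $V$. Then each $(V_i,\Delta_i)\dashrightarrow(V_{i+1},\Delta_{i+1})$ is an isomorphism between neighborhoods of the non-klt loci. Property (2) follows from adjunction, and (3) and (4) follow from Lemma \ref{mono}. For (1), it is enough to prove that neither $V_{i+1}$ nor $V_i$ contains a prime divisor lying over $\Xi_i$ when $i$ is large.

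Suppose that $P\subset V_{i+1}$ is such a divisor. By Lemma \ref{mono} and \ref{strata},
$$
A_{V_0}(\ord_P)\leq A_{V_i}(\ord_P)<A_{V_{i+1}}(\ord_P)\in\Lambda\subset[0,1].
$$
The center of $P$ on $V_0$ is not contained in $\lfloor\Delta_0\rfloor$. Since $(V_0,\Delta_0)$ is klt outside $\lfloor\Delta_0\rfloor$, there are only finitely many such $P$ with $A_{V_0}(\ord_P)<1$ (see \cite[Proposition 2.36]{km}), and each of them has $A_{V_0}(\ord_P)>0$. The set $\Lambda\cap[A_{V_0}(\ord_P),1]$ is finite, so each $P$ occurs for only finitely many $i$. Thus we may assume that no such $P$ exists. In particular, the maps $V_0\dashrightarrow V_i$ extract no divisors.

Now a prime divisor of $V_i$ lying over $\Xi_i$ must be contracted on $V_{i+1}$. Fix a projective resolution $\widetilde V$ of $V_0$. The map $\widetilde V\dashrightarrow V_i$ extracts no divisors. By the negativity lemma, the prime divisors that it contracts are linearly independent in $N^1(\widetilde V)$. Hence divisors are contracted for only finitely many $i$.
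\end{proof}

\begin{defn}[Relative difficulty]\label{diff}
A {\em test} is a triple $\tau=(X',V,c)$, where $X'$ is a model, $V$ is a stratum of $X'$, and $c\in\mathbb Q$. There are countably many tests.

Let $X''\succeq X'$. If $X'\dashrightarrow X''$ is an isomorphism at the generic point of $V$, let $V''$ be the strict transform of $V$ and put
$$
d_\tau(X''):=\#\{v\mid A_V(v)<c\leq A_{V''}(v)\}\in\mathbb Z_{\geq0}\cup\{\infty\}.
$$
Otherwise, put $d_\tau(X''):=\infty$.
\end{defn}

\begin{say}
Fix any chain of flips from $X'$ to $X''$. By \eqref{eq:neg}, the map $X'\dashrightarrow X''$ is an isomorphism at the generic point of $V$ if and only if no flipping locus in the chain contains the strict transform of $V$. So Lemma \ref{mono} gives
\begin{equation}\label{eq:mono}
d_\tau(X'')\leq d_\tau(X''')\quad\text{whenever}\quad X'\preceq X''\preceq X''' .
\end{equation}
We stress that $d_\tau(X'')$ depends on the model $X''$ and not on the chain which leads to it.
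\end{say}

\begin{prop}\label{key}
Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be an infinite sequence of flips. Then there is a test $\tau=(X_{i_0},V,c)$ such that $d_\tau(X_i)<\infty$ for every $i\geq i_0$ and $\lim_{i\to\infty}d_\tau(X_i)=\infty$.
\end{prop}

\begin{proof}
Take $(V_i,\Delta_i)$ as in Lemma \ref{reduce} and put $k:=\dim V_i$. By Lemma \ref{reduce} (1), there is a positive integer $r$ such that all the $r\Delta_i$ are integral. Put
$$
\Sigma_i(c):=\{v\mid A_{V_i}(v)<c\leq A_{V_{i+1}}(v)\}.
$$
This set is empty for $c\leq0$. By Lemmas \ref{cross} and \ref{reduce}, for infinitely many $i$ it is non-empty for some $c$ in the finite set $\frac1r\mathbb Z\cap(0,k+1]$.

Let $c$ be the smallest member of this finite set such that $\Sigma_i(c)\neq\emptyset$ for infinitely many $i$. Then we can choose $i_0$ such that $\Sigma_i(c-j)=\emptyset$ for all $i\geq i_0$ and all positive integers $j$. By Lemma \ref{finite} and Lemma \ref{reduce} (3), the set $\Sigma_i(c)$ is finite for $i\geq i_0$.

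Put $\tau:=(X_{i_0},V_{i_0},c)$. Since log discrepancies do not decrease, we have
$$
d_\tau(X_i)=\sum_{i_0\leq l<i}\#\Sigma_l(c).
$$
Every term is finite, and infinitely many terms are positive integers.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

By Proposition \ref{key}, an infinite sequence passes every level of some relative difficulty. We show that the flips which pass a high level have small total weight.

\begin{proof}[Proof of Theorem \ref{main}]
For a test $\tau=(X',V,c)$ and an integer $M\geq0$, put
$$
\mathcal E(\tau,M):=\{e\in\mathcal F\mid X'\preceq X_e,\ \ d_\tau(X_e)\leq M<d_\tau(X_e^+)<\infty\}.
$$

\begin{step}\label{step1}
Fix $\tau$ and a general class $G$. We claim that $\mathcal F_G\cap\mathcal E(\tau,M)$ has at most one element for every $M$, and is empty for large $M$.

Suppose that it contains two distinct flips $e$ and $e'$. By Lemma \ref{line} (1) and (2), we may assume that $X_e^+\preceq X_{e'}$. Then \eqref{eq:mono} gives
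$$
M<d_\tau(X_e^+)\leq d_\tau(X_{e'})\leq M,
$$
which is impossible.

Next, consider the flips $e\in\mathcal F_G$ with $X'\preceq X_e$ and $d_\tau(X_e^+)<\infty$. If there are none, the claim is clear. Otherwise, by Lemma \ref{line} (3), one of them has the largest value of $t(G,e)$. Call it $e_*$. By Lemma \ref{line} (2) and \eqref{eq:mono}, all of these flips satisfy $d_\tau(X_e^+)\leq d_\tau(X_{e_*}^+)$. Hence $\mathcal F_G\cap\mathcal E(\tau,M)=\emptyset$ for $M\geq d_\tau(X_{e_*}^+)$.
\end{step}

\begin{step}
We construct $\mathcal E$. By the definition of the weights,
$$
\sum_{e\in\mathcal E(\tau,M)}w(e)=\int_{\mathcal N}\#\bigl(\mathcal F_G\cap\mathcal E(\tau,M)\bigr)\,d\mu(G).
$$
By Step \ref{step1}, for almost every $G$ the integrand is at most one and tends to zero as $M\to\infty$. So the sum tends to zero by dominated convergence.

Enumerate the tests as $\tau_1,\tau_2,\dots$. For each $a\geq1$, choose integers $0\leq M_{a,1}<M_{a,2}<\cdots$ such that
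$$
\sum_{e\in\mathcal E(\tau_a,M_{a,b})}w(e)<2^{-a-b}\varepsilon\quad\text{for every } b\geq 1.
$$
Put $\mathcal E:=\bigcup_{a,b\geq1}\mathcal E(\tau_a,M_{a,b})$. Then $\sum_{e\in\mathcal E}w(e)<\varepsilon$.
\end{step}

\begin{step}
Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be an infinite sequence of flips, and let $\tau_a=(X_{i_0},V,c)$ be the test given by Proposition \ref{key}. The numbers $d_{\tau_a}(X_i)$ for $i\geq i_0$ start from zero, are finite, and tend to infinity. Therefore the sequence contains a member of $\mathcal E(\tau_a,M_{a,b})$ for every $b$. A single flip $e$ belongs to only finitely many of these sets, because membership requires $M_{a,b}<d_{\tau_a}(X_e^+)<\infty$. Hence the sequence contains infinitely many members of $\mathcal E$.
\end{step}

This proves Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is clear from Definition \ref{random}. For the second, we use induction on the Picard number. There are only countably many ways to reach a first divisorial contraction. So it is enough to show that the random MMP consists of an infinite sequence of flips with probability zero.

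For a model $X'$, let $p_k(X')$ be the probability that the random MMP reaches $X'$ within $k$ steps. We claim that
\begin{equation}\label{eq:visit}
p_k(X')\leq\frac{\mu(U(X'))}{\mu(U(X))}.
\end{equation}
This is clear if $k=0$ or $X'=X$. Assume it for $k$, and let $X'\neq X$. Then
$$
p_{k+1}(X')\leq\sum_{X_e^+=X'}p_k(X_e)\,\frac{w(e)}{\mu(U(X_e))}\leq\frac{1}{\mu(U(X))}\sum_{X_e^+=X'}w(e).
$$
By Lemma \ref{select} (3), each $U(e)$ in this sum is contained in $U(X')$, and $t(G,e)=\inf I(G,X')$ for $G\in U(e)$. By Lemma \ref{line} (1), a general $G$ lies in at most one of these sets. So the last sum is at most $\mu(U(X'))$, and \eqref{eq:visit} follows.

No model is visited twice. Hence, by \eqref{eq:visit}, a given flip $e\in\mathcal F$ is performed with probability at most $w(e)/\mu(U(X))$. Take $\mathcal E$ as in Theorem \ref{main}. An infinite sequence must contain a member of $\mathcal E$, and this happens with probability less than $\varepsilon/\mu(U(X))$. Since $\varepsilon>0$ is arbitrary, we are done.
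\end{proof}

\begin{rem}[Other weights]
The MMP with scaling enters the proof of Theorem \ref{main} only through Lemma \ref{line}. Let $\nu$ be any probability measure on the countable set of finite sequences of flips between models, and define $w(e)$ to be the $\nu$-probability that the sequence contains $e$. Step \ref{step1} applies to each finite sequence in place of $\mathcal F_G$. So Theorem \ref{main} also holds for these weights, and in this form it does not use Theorem \ref{scaling}.
\end{rem}

\end{document}
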